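\documentclass[11pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\DD}{\mathcal{D}^{\infty}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\Sh}{\mathcal{S}}
\newcommand{\Ash}{\mathcal{A}}
\newcommand{\Db}{\mathrm{D}^{\mathrm{b}}}
\newcommand{\Sol}{\operatorname{Sol}}
\newcommand{\shom}{\mathcal{H}om}
\newcommand{\rhom}{R\mathcal{H}om}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bnum}{\begin{enumerate}[{\rm(i)}]}
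\newcommand{\enum}{\end{enumerate}}

\begin{document}

\title{A Riemann--Hilbert correspondence for $\R$-constructible sheaves
and differential operators of infinite order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The sheaf $\DD_X$ of differential operators of infinite order on a complex
manifold $X$ acts on $\OO_X$. Sato's equations for theta functions show that
a finite complex of such operators may have a solution complex which is
$\R$-constructible without being $\C$-constructible. We prove that every
$\R$-constructible complex $F$ arises in this way. More precisely,
$\rhom(F,\OO_X)$ is perfect over $\DD_X$, and this functor is an
anti-equivalence onto the category of $\R$-holonomic complexes. Perfectness
even holds for constructible sheaves on topologically embedded polyhedra.
\end{abstract}

\section*{Introduction}

The Riemann--Hilbert correspondence \cite{K2,Me} describes the
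$\C$-constructible sheaves on a complex manifold $X$ by means of differential
equations. Equations of finite order cannot produce a sheaf as simple as the
constant sheaf on a half-plane, because their characteristic varieties are
complex analytic. We show here that equations of infinite order produce every
$\R$-constructible sheaf, and do so in an essentially unique way.

Sato \cite{Sa} discovered that the theta zero-value, whose natural boundary
is the real line, is governed by finitely many equations of infinite order.
Starting from this example, Sato, Kashiwara and Kawai \cite{SKK2} introduced
the $\R$-holonomic complexes of $\DD_X$-modules and proved that their
solution complexes are $\R$-constructible (see \cite{Kap} for a recent
treatment of the theta systems). These complexes are perfect, that is, locally
given by finitely many matrices of operators. Prosmans and Schneiders
\cite{PS} showed that a perfect complex can be recovered from its solution
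complex if the topology of the latter is retained, and a related equivalence
without finiteness conditions appears in \cite{Sc}. There remains the
existence half of the Riemann--Hilbert problem: is every $\R$-constructible
complex the solution complex of a perfect one? To our knowledge this has
remained open, the available examples being the $\C$-constructible complexes
and those derived from theta functions.

We answer this question affirmatively, on any complex manifold. The functors
\[
\Sol(\MM)=\rhom_{\DD_X}(\MM,\OO_X),\qquad \Psi(F)=\rhom_{\C_X}(F,\OO_X)
\]
are quasi-inverse anti-equivalences between $\R$-holonomic and
$\R$-constructible complexes (Theorem~\ref{th:RH}). The perfectness of
$\Psi(F)$ does not even require subanalyticity: it is enough that $F$ be
constructible on a polyhedron embedded in $X$ by a continuous map. It follows,
for instance, that the holomorphic functions on a bounded subanalytic
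pseudoconvex domain of $\C^d$, or on any Jordan domain of $\C$, are generated
by finitely many of them under operators with entire coefficients.

The method has a parallel in the treatment of star-exponentials by Dito and Schapira
\cite{DS}. There, $\exp(t\hbar^{-1}P)$ has no finite order, but for $t$ near
$0$ it becomes a symbol in the Laplace transform of a convolution algebra of
cohomology classes with compact support, where it corresponds to a resolvent.
Here the large parameter is discrete. Consider a series
\[
\sum_{n\in\N^m}\exp\bigl(r^N\ell(n/r,x)\bigr),\qquad r=n_1+\dots+n_m,
\]
where $\ell(\theta,x)$ is affine in $x$ and merely continuous in $\theta$, a
point of a simplex. With $\hbar^{-1}=r^N$, the quotient of two neighboring
terms is $\exp(t\hbar^{-1}P)$, where $P$ is affine with bounded coefficients
and $t\to0$. Such quotients are values of symbols of infinite order, which we
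obtain as series of resolvents. Hence the shifts of $n$ act on a direct
summand of a perfect module. Their Koszul complex is perfect, and we prove
that its solution complex is the Radon transform of the simplex. No quadratic
form and no Heisenberg relation is involved. The inversion of the Radon
transform then gives all constructible sheaves.

Several other ingredients are classical. The interpolation in
Section~\ref{s:symbols} is of the kind studied in \cite{BT}, and sparse
exponential series are treated by equations of infinite order in \cite{Kaw}.
The comparison of cochains with forms is Whitney's \cite{Wh}, and the
sheaf-theoretic Radon transform goes back to \cite{Br}. The use of the diagonal
in Section~\ref{s:radon} follows the holonomic case \cite{KK,Me} (see also
\cite{PS}), and the local duality in Section~\ref{s:RH} follows \cite{K1}.

\section{Symbols}\label{s:symbols}

\subsubsection*{The sheaf $\DD_X$}

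We follow \cite{KS} for sheaves and \cite{SKK1} for operators. Throughout,
$X$ has dimension $d\geq1$, $V=\C^d$,
$\langle x,\xi\rangle=\sum x_i\xi_i$, $\N=\{0,1,\dots\}$ and
$D'F=\rhom(F,\C_X)$.

On an open set $U\subset V$, a section of $\DD_V$ is a series
$P=\sum_\alpha p_\alpha(x)\partial^\alpha$, with $p_\alpha\in\OO(U)$ and
$\sup_K|p_\alpha|=O(\eps^{|\alpha|}/\alpha!)$ for each compact set
$K\subset U$ and each $\eps>0$. Equivalently, its total symbol
$g=\sigma(P)=\sum p_\alpha(x)\xi^\alpha$ is holomorphic on $U\times\C^d$ and
satisfies
\begin{equation}\label{eq:infra}
\sup_{x\in K}|g(x,\xi)|=O(e^{\eps|\xi|})
\quad\text{for all compact $K\subset U$ and all $\eps>0$.}
\end{equation}
We have $Pe^{\langle x,\xi\rangle}=\sigma(P)e^{\langle x,\xi\rangle}$, and
$\sigma(P\circ h(\partial))=\sigma(P)h(\xi)$ when $h(\partial)$ has constant
coefficients. Cauchy's inequalities give, for each small $\delta>0$, a constant
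$C$ such that
\begin{equation}\label{eq:local}
|Pu(x)|\leq C\sup_{|x'-x|\leq\delta}|u(x')|\qquad(x\in K).
\end{equation}
The formal adjoint $P\mapsto P^*$ is an anti-automorphism of $\DD_U$.

Let $\Delta\subset U\times U$ be the diagonal. By \cite{SKK1},
\begin{equation}\label{eq:diag}
H^j_\Delta(\OO_{U\times U})=0\text{ for }j\neq d,\qquad
H^d_\Delta(\OO_{U\times U})\simeq\DD_U.
\end{equation}
Here the action of $P$ in the first variable becomes left multiplication by
$P$, and its action in the second variable becomes right multiplication by
$P^*$.

\subsubsection*{The convolution algebra $H^d_{\{0\}}(V;\OO_V)$}

For $x\in V$, the complex $\RG_{\{x\}}(V;\OO_V)$ is concentrated in degree
$d$. Its cohomology $B_x$ is a Fr\'echet space. The residue pairing identifies
the dual of $B_x$ with the space of germs $\OO_x$, and makes $P$ the transpose
of $P^*$ (see \cite{Ma}).

The Laplace transform identifies the convolution algebra $B_0$ with the
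Fr\'echet algebra $E_0$ of entire functions $g(\xi)$ satisfying
\eqref{eq:infra}. In these terms, $\OO_x$ is the dual of $E_0$ for the pairing
\begin{equation}\label{eq:pairing}
(g,u)\mapsto(g(\partial)u)(x),
\end{equation}
as one also sees directly on Taylor coefficients. The transpose of
multiplication by $h(\xi)$ is $h(\partial)$.

\subsubsection*{Perfect complexes}

\begin{definition}
An object of $\Db(\DD_X)$ is \emph{strictly perfect} if it is isomorphic to a
bounded complex of free modules of finite rank. It is \emph{perfect} if it is
locally strictly perfect.
\end{definition}

If $\MM$ is such a complex of free modules on $U\subset V$, then $\Sol(\MM)$
is a bounded complex
\begin{equation}\label{eq:sol}
\cdots\longrightarrow\OO_U^{n_{j-1}}\xrightarrow{P_{j-1}}\OO_U^{n_j}
\xrightarrow{\ P_j\ }\OO_U^{n_{j+1}}\longrightarrow\cdots
\end{equation}
whose differentials are matrices of operators. We write $\MM^*$ for
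$\rhom_{\DD_U}(\MM,\DD_U)$, made into a complex of left modules by
$P\mapsto P^*$. This is a duality on strictly perfect objects, and
$\Sol(\MM^*)$ is the formal transpose of \eqref{eq:sol}.

Division by $\xi_i$ preserves \eqref{eq:infra}. Hence the Koszul complex of
$\partial_1,\dots,\partial_d$, acting on the right on $\DD_U$, resolves
$\OO_U$. So $\OO_U$ is strictly perfect, $\OO_U^*\simeq\OO_U[-d]$ and
$\Sol(\OO_U)\simeq\C_U$.

\begin{lemma}\label{le:triang}
Let $U\subset V$ be a Stein open set. Then $H^j(U;\DD_U)=0$ for $j>0$, and the
strictly perfect objects form a triangulated subcategory of $\Db(\DD_U)$.
\end{lemma}
\begin{proof}
Let $\pi\colon U\times\C^d\to U$ be the projection. The map
$P\mapsto\sum\alpha!\,p_\alpha(x)\eta^\alpha$ is an isomorphism of sheaves of
vector spaces $\DD_U\simeq\pi_*\OO_{U\times\C^d}$. Cartan's Theorem~B shows
that the higher direct images vanish, and then gives the first assertion.
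Consequently, any morphism in $\Db(\DD_U)$ between bounded complexes of free
modules of finite rank is represented by a chain map. Its cone is a complex of
the same kind.
\end{proof}

\subsubsection*{Division and interpolation}

Call a set $\{\mu_j\}_{j\geq1}\subset\C$ \emph{thin} if $|\mu_j|\geq j^3$ for
all $j$ and $|\mu_j-\mu_k|\geq1$ for $j\neq k$. We attach to it the entire
function $p(\zeta)=\prod_j(1-\zeta/\mu_j)$.

Fix thin sets $\Lambda_1,\dots,\Lambda_d$, with functions $p_1,\dots,p_d$. For
$0\leq i\leq d$, let $E_i(U)$ be the Fr\'echet space of holomorphic functions
on $U\times\Lambda_1\times\dots\times\Lambda_i\times\C^{d-i}$ which satisfy
\eqref{eq:infra}. Let $E_i$ be the corresponding space of functions
independent of $x$.

\begin{lemma}\label{le:interp}
For $1\leq i\leq d$, restriction gives an exact sequence
\[
0\longrightarrow E_{i-1}(U)\xrightarrow{\,p_i(\xi_i)\,}E_{i-1}(U)
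\longrightarrow E_i(U)\longrightarrow0.
\]
The same holds for the spaces $E_{i-1}$ and $E_i$.
\end{lemma}
\begin{proof}
Write $\zeta=\xi_i$, $p=p_i$, $\Lambda_i=\{\mu_j\}$, and let $(x,\xi')$ be the
other variables. Choose an exhaustion $(K_\nu)$ of $U$ by compact sets, and put
\[
\|f\|_\nu=\sup_{x\in K_\nu,\,\xi'}|f(x,\xi')|e^{-|\xi'|/\nu}.
\]
Then \eqref{eq:infra} means that $\|g(\zeta,\cdot)\|_\nu=O(e^{\eps|\zeta|})$
for all $\nu$ and $\eps$. In the second assertion, one simply omits $x$.

\smallskip\noindent
(i) Since $\log(1+s)\leq\sqrt s$ and $\sum j^{-3/2}<3$, both $|p(\zeta)|$ and
$|p(\zeta)/(\zeta-\mu_j)|$ are at most $e^{3\sqrt{|\zeta|}}$.

Let $Z$ be the complement of the disjoint open discs $|\zeta-\mu_j|<1/2$, and
take $\zeta\in Z$ with $|\zeta|\geq1$. At most $(2|\zeta|)^{1/3}$ indices
satisfy $|\mu_j|\leq2|\zeta|$, and for these
$|1-\zeta/\mu_j|\geq1/(4|\zeta|)$. For the other indices,
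$|1-\zeta/\mu_j|\geq e^{-2\sqrt{|\zeta/\mu_j|}}$. Hence
$1/p=O(e^{\eps|\zeta|})$ on $Z$ for all $\eps$. The maximum principle, applied
to $(\zeta-\mu_j)/p$ on the $j$-th disc, gives
$1/p'(\mu_j)=O(e^{\eps|\mu_j|})$.

\smallskip\noindent
(ii) Multiplication by $p$ is well defined by (i), and is injective. If
$g\in E_{i-1}(U)$ vanishes for $\zeta\in\Lambda_i$, then $g/p$ is holomorphic.
It satisfies the required estimate on $Z$ by (i), and on the discs by the
maximum principle.

\smallskip\noindent
(iii) Let $(a_j)\in E_i(U)$, where $a_j$ is the value at $\zeta=\mu_j$. By (i)
and a diagonal argument, there are positive numbers $\eta_j\to0$ such that,
for each $\nu$, we have $\|a_j/p'(\mu_j)\|_\nu\leq e^{\eta_j|\mu_j|}$ for $j$
large. Put $k_j=\lceil\eta_j|\mu_j|\rceil+j$, so that $k_j=o(|\mu_j|)$, and
consider the series of resolvents
\[
g=p(\zeta)\sum_j\frac{a_j}{p'(\mu_j)}\,
\frac{(\zeta/\mu_j)^{k_j}}{\zeta-\mu_j}.
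\]
Fix $\nu$ and $\eps$. As soon as $k_j\leq\eps|\mu_j|$, we have
\[
|\zeta/\mu_j|^{k_j}e^{-\eps|\zeta|}
\leq\Bigl(\frac{k_j}{e\eps|\mu_j|}\Bigr)^{k_j}\leq e^{-k_j}.
\]
So, for $j$ large, the seminorm $\|\cdot\|_\nu$ of the $j$-th term of $g$ is at
most $e^{-j}e^{\eps|\zeta|+3\sqrt{|\zeta|}}$. Thus $g\in E_{i-1}(U)$, and
$g(\mu_j,\cdot)=a_j$.
\end{proof}

\section{The modules of exponentials}\label{s:modules}

\subsubsection*{The sheaves $\MM_L$ and $\Sh_L$}

Let $L=(L_a)_{a\in A}$ be a countable family of affine functions
$L_a(x)=\langle x,\lambda_a\rangle+b_a$ on $V$, with
$\sum_ae^{-\delta|\lambda_a|}<\infty$ for all $\delta>0$.

\begin{definition}
\bnum
\item A section of $\MM_L$ on $U$ is a family $(u_a)\in\OO(U)^A$ such that
$\sup_K|u_ae^{-L_a}|=O(e^{\eps|\lambda_a|})$ for all compact $K\subset U$ and
all $\eps>0$.
\item The sheaf $\Sh_L$ is the subsheaf of the constant sheaf with fiber $\C^A$
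whose stalk at $x$ consists of the families $(c_a)$ such that
$|c_ae^{L_a(x)}|=O(e^{-\delta|\lambda_a|})$ for some $\delta>0$.
\enum
\end{definition}

The condition in (ii) is open in $x$, so it does define a subsheaf. By
\eqref{eq:local}, applying an operator to each $u_a$ costs at most a factor
$C_\delta e^{\delta|\lambda_a|}$, with $\delta$ arbitrarily small. Hence
$\MM_L$ is a $\DD_V$-module. For local sections $c$ and $u$, the series
$\sum c_au_a$ converges locally uniformly and is $\DD_V$-linear in $u$. We
obtain a morphism
\begin{equation}\label{eq:StoSol}
\Sh_L\longrightarrow\Sol(\MM_L).
\end{equation}

\begin{remark}\label{re:inv}
The following operations are compatible with \eqref{eq:StoSol}.
\bnum
\item Changing $\lambda_a$ and $b_a$ by $o(|\lambda_a|)$ changes neither
$\MM_L$ nor $\Sh_L$.
\item Adding arbitrary constants $\beta_a$ to the $b_a$ gives isomorphic
sheaves, by $u_a\mapsto e^{\beta_a}u_a$ and $c_a\mapsto e^{-\beta_a}c_a$.
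\item A partition of $A$ into two subsets splits both sheaves as direct sums.
\enum
\end{remark}

\subsubsection*{Free resolutions}

\begin{lemma}\label{le:product}
Let $\Lambda=\Lambda_1\times\dots\times\Lambda_d$ be a product of thin sets,
and let $L=(\langle x,\mu\rangle)_{\mu\in\Lambda}$. Then $\MM_L$ is strictly
perfect and \eqref{eq:StoSol} is an isomorphism.
\end{lemma}
\begin{proof}
(i) On symbols, the morphism $\DD_V\to\MM_L$,
$P\mapsto(Pe^{\langle x,\mu\rangle})_\mu$, is the restriction map
$E_0(U)\to E_d(U)$. By Lemma~\ref{le:interp}, $p_1(\xi_1),\dots,p_d(\xi_d)$ is
a regular sequence on $E_0(U)$ with quotient $E_d(U)$. So the Koszul complex of
the $p_i(\partial_i)$, acting on the right on $\DD_V$, resolves $\MM_L$.

\smallskip\noindent
(ii) By (i), $\Sol(\MM_L)_x$ is the Koszul complex of the $p_i(\partial_i)$
acting on $\OO_x$. By \eqref{eq:pairing}, it is the topological dual of the
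Koszul complex of $E_0$, which resolves $E_d$. The dual of an exact sequence of
Fr\'echet spaces is exact. Hence $\Sol(\MM_L)_x$ is concentrated in degree $0$,
where it is the dual of $E_d$.

This dual consists of the families $(c'_\mu)$ which are $O(e^{-\delta|\mu|})$
for some $\delta>0$. Such a family corresponds under \eqref{eq:pairing} to the
germ $z\mapsto\sum c'_\mu e^{\langle z-x,\mu\rangle}$. This germ is the value,
on the generator of $\MM_L$, of the morphism attached to
$c_\mu=c'_\mu e^{-\langle x,\mu\rangle}$. These families $c$ are exactly the
elements of $(\Sh_L)_x$.
\end{proof}

\begin{proposition}\label{pr:sparse}
Assume that $A=\{1,2,\dots\}$ and $|\lambda_a|/a^3\to\infty$. Then there is a
$\DD_V$-module $\MM'$ such that $\MM_L\oplus\MM'$ is strictly perfect, and
\eqref{eq:StoSol} is an isomorphism.
\end{proposition}
\begin{proof}
Fix $i$, and write the $i$-th coordinate of $\lambda_a$ as $\rho_a\omega_a$,
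with $\rho_a\geq0$ and $|\omega_a|=1$. We choose $\mu_{i,a}$, by induction on
$a$, among the $a$ points
\[
(\rho_a+a^3+2k)\,\omega_a,\qquad0\leq k<a.
\]
Each of the $a-1$ earlier choices is at distance less than $1$ from at most one
of these points. So we can arrange that $\Lambda_i=\{\mu_{i,a}\}_a$ is thin.

The points $\mu_a=(\mu_{1,a},\dots,\mu_{d,a})$ are distinct elements of
$\Lambda_1\times\dots\times\Lambda_d$, and
$\mu_a-\lambda_a=O(a^3)=o(|\lambda_a|)$. By Remark~\ref{re:inv}, the module
$\MM_L$ and the morphism \eqref{eq:StoSol} are direct summands of those in
Lemma~\ref{le:product}.
\end{proof}

\section{The complex $\Theta_\ell$}\label{s:theta}

Let $m\geq1$ and $N=4m$. On $\R_+^m=[0,\infty)^m$ put $r(t)=t_1+\dots+t_m$,
and let $Q$ be the simplex $\{r=1\}$. Let $\Sigma$ be the unit sphere of
$\C^d$. Given a continuous map $(y,\xi)\colon Q\to V\times\Sigma$, set
\[
\ell(\theta,x)=\langle x-y(\theta),\xi(\theta)\rangle,\qquad
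L_t(x)=r(t)^N\ell(t/r(t),x),\qquad L_0=0.
\]
We consider the family $L=(L_n)_{n\in\N^m}$, for which $|\lambda_n|=r(n)^N$.
Enumerate $\N^m$ so that $r$ is nondecreasing. The $a$-th element $n$ then
satisfies $a\leq(r(n)+1)^m$, so Proposition~\ref{pr:sparse} applies.

The map $(y,\xi)$ is uniformly continuous. Hence, uniformly for $s$ bounded and
$t,t+s\in\R^m_+$,
\begin{equation}\label{eq:slow}
\text{the coefficients of $L_{t+s}-L_t$ are $o(r(t)^N)$ as $r(t)\to\infty$.}
\end{equation}
Let $e_1,\dots,e_m$ be the standard basis. By \eqref{eq:slow}, the shifts
\[
(S_iu)_n=u_{n-e_i}\ \text{ if $n_i>0$},\qquad(S_iu)_n=0\ \text{ if $n_i=0$},
\]
preserve $\MM_L$. They are commuting $\DD_V$-linear endomorphisms.

\begin{definition}
The complex $\Theta_\ell$ is the Koszul complex of $S_1-1,\dots,S_m-1$ acting
on $\MM_L$, placed in degrees $-m,\dots,0$.
\end{definition}

\subsubsection*{Cochains with growth conditions}

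Let $\psi\colon Q\to\R$ be continuous. For $\delta>0$ put
\[
w_\delta(t)=\exp\bigl(-r(t)^N(\psi(t/r(t))+\delta)\bigr),\qquad w_\delta(0)=1.
\]
As in \eqref{eq:slow}, for $s$ bounded we have
\begin{equation}\label{eq:weight}
w_\delta(t+s)\leq Cw_{\delta/2}(t).
\end{equation}
Decompose $\R^m_+$ into the cubes $n+[0,1]^J$, with $n\in\N^m$ and
$J\subset\{1,\dots,m\}$. We introduce three complexes.
\begin{itemize}
\item $C^\bullet(\psi)$ consists of the cubical cochains whose values on
$n+[0,1]^J$ are $O(w_\delta(n))$ for some $\delta>0$.
\item $A^\bullet(\psi)$ consists of the $C^\infty$ forms on $\R_+^m$ for which
there is a $\delta>0$ such that each partial derivative of each coefficient is
$O(w_\delta)$.
\item Let $B$ be the simplex $\{s\in\R_+^{m+1};\ s_0+\dots+s_m=1\}$. Identify
$\{s_0>0\}$ with $\R_+^m$ by $t_i=s_i/s_0$, and $\{s_0=0\}$ with $Q$. The set
$B_\psi=\R_+^m\cup\{\psi<0\}$ is open in $B$, and $A_c^\bullet(B_\psi)$
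consists of the $C^\infty$ forms on $B$ with compact support in $B_\psi$.
\end{itemize}
In the coordinates $t$, a $C^\infty$ form on $B$ is bounded together with all
its derivatives. Hence $A_c^\bullet(B_\psi)\subset A^\bullet(\psi)$. By
\eqref{eq:weight} and Stokes' formula, integration on the cubes gives a chain
map $I\colon A^\bullet(\psi)\to C^\bullet(\psi)$.

\begin{lemma}\label{le:cochains}
The two maps $A_c^\bullet(B_\psi)\to A^\bullet(\psi)\to C^\bullet(\psi)$ are
quasi-isomorphisms.
\end{lemma}
\begin{proof}
(i) We first treat $I$. Choose $\rho\in C_c^\infty((0,1))$ with integral $1$.
In one variable, for a $0$-cochain $c$ and a $1$-cochain $c'$, define on
$[n,n+1]$
\[
Wc=c_n+(c_{n+1}-c_n)\int_0^{t-n}\rho,\qquad Wc'=c'_n\,\rho(t-n)\,dt.
\]
Then $W$ is a chain map into the smooth forms, and $IW=1$. Put $h=0$ on
functions, and for a $1$-form $\omega$ put
\[
(h\omega)(t)=\int_0^t(\omega-WI\omega)=\int_{\lfloor t\rfloor}^t(\omega-WI\omega).
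\]
We have $dh+hd=1-WI$.

In $m$ variables, let $\Pi_i$ and $h_i$ be the operators $WI$ and $h$ acting in
the variable $t_i$, with the usual sign rule. Let $W$ now denote the tensor
product of the one-variable maps. Then $IW=1$ and $WI=\Pi_1\cdots\Pi_m$, and
$\sum_ih_i\Pi_1\cdots\Pi_{i-1}$ is a homotopy between $1$ and $WI$.

For each of these operators, a derivative of the output at $t$ is bounded by a
constant times the supremum of finitely many derivatives (or values) of the
input within a fixed distance of $t$. By \eqref{eq:weight}, they preserve the
growth conditions. Thus $I$ is a homotopy equivalence.

\smallskip\noindent
(ii) Let $\Ash_B^\bullet$ be the de Rham complex of sheaves on $B$. Let
$\Ash_\psi^\bullet$ be the complex of sheaves on $B$ whose sections on an open
set $O$ are the forms on $O\cap\R_+^m$ satisfying the estimates of
$A^\bullet(\psi)$ near each point of $O\cap Q$. Since $Q$ is compact, the first
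map of the lemma is induced on global sections by
\[
(\Ash_B^\bullet)_{B_\psi}\longrightarrow\Ash^\bullet_\psi .
\]
All these sheaves are $C^\infty_B$-modules, hence soft. It is therefore enough
to compare the cohomology of the stalks. The stalks coincide at the points of
$\R_+^m$.

Fix $\theta_0\in Q$ and use polar coordinates $t=r\theta$. A change of
coordinates introduces only powers of $r$, which are absorbed by decreasing
$\delta$. By the continuity of $\psi$, a germ of $\Ash^\bullet_\psi$ at
$\theta_0$ is a form $\omega=\alpha+dr\wedge\beta$, defined for $r\geq R$ and
$\theta$ near $\theta_0$, all of whose derivatives are $O(e^{-\kappa r^N})$ for
some $\kappa>\psi(\theta_0)$. Here $\alpha$ and $\beta$ do not involve $dr$.

\smallskip\noindent
(a) Assume $\psi(\theta_0)\geq0$. Then $\kappa>0$, and
$\omega\mapsto-\int_r^\infty\beta\,dr$ is a contracting homotopy which
preserves the estimates. The stalk is acyclic, and the stalk of
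$(\Ash_B^\bullet)_{B_\psi}$ is zero.

\smallskip\noindent
(b) Assume $\psi(\theta_0)<0$. We may take $\kappa<0$. The operator
$\omega\mapsto\int_R^r\beta\,dr$ preserves the estimates, after slightly
decreasing $\kappa$, and the forms independent of $r$ satisfy them. So a closed
germ is cohomologous to the closed form $\alpha|_{r=R}$. By the Poincar\'e
lemma on a convex neighborhood of $\theta_0$ in $Q$, the cohomology reduces to
the constants in degree $0$. The same is true for $(\Ash^\bullet_B)_{B_\psi}$.
\end{proof}

\subsubsection*{The solutions of $\Theta_\ell$}

Let $p\colon B\times V\to V$ be the projection, and set
\[
\Omega_\ell=\{(\theta,x)\in Q\times V;\ \re\ell(\theta,x)<0\}.
\]

\begin{theorem}\label{th:theta}
\bnum
\item The complex $\Theta_\ell$ is strictly perfect on $V$.
\item One has $\Sol(\Theta_\ell)\simeq Rp_!\C_{\Omega_\ell}$.
\item The stalks of the cohomology sheaves of $\Sol(\Theta_\ell)$ have at most
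countable dimension.
\enum
\end{theorem}
\begin{proof}
(i) Take $\MM'$ as in Proposition~\ref{pr:sparse}, and extend each $S_i$ by
zero on $\MM'$. Then $S_i-1$ is invertible on $\MM'$, so the Koszul complex of
$\MM_L\oplus\MM'$ is quasi-isomorphic to $\Theta_\ell$. Its terms are strictly
perfect, and Lemma~\ref{le:triang} applies.

\smallskip\noindent
(ii) By Proposition~\ref{pr:sparse}, $\Sol(\Theta_\ell)$ is the Koszul complex
of the transposed operators $c\mapsto(c_{n+e_i}-c_n)_n$ acting on $\Sh_L$. It
is a subcomplex of the constant sheaf of all cubical cochains, and its stalk at
$x$ is $C^\bullet(\psi_x)$, where $\psi_x=\re\ell(\cdot,x)$.

Consider the open set $\widetilde\Omega=(\R_+^m\times V)\cup\Omega_\ell$ of
$B\times V$. The complex $(\Ash_B^\bullet\boxtimes\C_V)_{\widetilde\Omega}$
resolves $\C_{\widetilde\Omega}$ by sheaves which are soft on the fibers of
$p$. By proper base change, its direct image represents
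$Rp_!\C_{\widetilde\Omega}$. This direct image is the subcomplex of the
constant sheaf of forms on $B$ whose stalk at $x$ is
$A_c^\bullet(B_{\psi_x})$. So $I$ induces a morphism of complexes of sheaves
from it to $\Sol(\Theta_\ell)$, and this is a quasi-isomorphism by
Lemma~\ref{le:cochains}.

Finally $\RG_c(\R_+^m;\C)=0$, whence
$Rp_!\C_{\widetilde\Omega}\simeq Rp_!\C_{\Omega_\ell}$.

\smallskip\noindent
(iii) The stalks are the spaces $H^j_c(\{\psi_x<0\};\C)$. An open subset of $Q$
is the union of an increasing sequence of complements of subpolyhedra, and each
of these has finite-dimensional cohomology with compact support.
\end{proof}

\begin{example}
For $d=m=1$ and $\ell=x$, the solution complex is the constant sheaf on the
open half-plane $\{\re x<0\}$, generated by $\sum_{n\geq0}\exp(n^4x)$. This is
the analogue of Sato's example.
\end{example}

\section{The Radon transform and the complex $\Psi(F)$}\label{s:radon}

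\subsubsection*{Holomorphic parameters}

Let $U\subset V$ be open. Denote by $q_1,q_2$ the projections of $U\times U$
and by $\delta_U$ the diagonal embedding. For $G\in\Db(\C_U)$, set
\[
T(G)=\delta_U^!(G\boxtimes\OO_U)\in\Db(\DD_U),
\]
the operators acting on the second factor. The functor $T$ is triangulated.

\begin{lemma}\label{le:kunneth}
Assume that the cohomology stalks of the complex \eqref{eq:sol} have at most
countable dimension. Then the $q_2^{-1}\DD_U$-linear morphism of complexes
\[
(\OO_U^{n_\bullet},P_\bullet)\boxtimes\OO_U\longrightarrow
(\OO_{U\times U}^{n_\bullet},P_\bullet),
\]
in which the $P_j$ act in the first variable, is a quasi-isomorphism.
\end{lemma}
\begin{proof}
Fix $(x,y)\in U\times U$ and a degree $j$. Let $H\subset\OO_x^{n_j}$ be a
complement of the coboundaries in the cocycles, and write it as an increasing
union of finite-dimensional subspaces $H_l$. We must show that $H\otimes\OO_y$
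maps bijectively to the cohomology of the target.

Let $O_k$ be the Banach space of bounded holomorphic functions on the polydisc
with center $x$ and radius $1/k$. For $k$ large, our operators map $O_k$
continuously into $O_{k+1}$. A germ at $(x,y)$ is a series
$\sum_\beta u_\beta\,(y'-y)^\beta$ such that $(\rho^{|\beta|}u_\beta)_\beta$ is
bounded in some $O_k$ for some $\rho>0$. The operators act on each $u_\beta$
separately. Comparing coefficients proves injectivity.

Let $Z_k$ be the closed subspace of cocycles in $O_k^{n_j}$. For $l$ large,
\[
\{(u,v,h)\in Z_k\times O_l^{n_{j-1}}\times H_l;\ u=P_{j-1}v+h\text{ as germs}\}
\]
is a Banach space, and $Z_k$ is the union of the projections of these spaces.
By Baire's theorem and the open mapping theorem, one of the projections is onto
and open. Hence the coefficients of a cocycle can be written
$u_\beta=P_{j-1}v_\beta+h_\beta$, with $\rho^{|\beta|}(v_\beta,h_\beta)$ bounded
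in $O_l^{n_{j-1}}\times H_l$. Summing over $\beta$ proves surjectivity.
\end{proof}

\begin{proposition}\label{pr:dual}
Let $\MM$ be strictly perfect on $U$, and assume that the cohomology stalks of
$\Sol(\MM)$ have at most countable dimension. Then
\[
T(\Sol(\MM))\simeq\MM^*[-d].
\]
In particular, $T(\Sol(\MM))$ is strictly perfect, and $\Sol(\MM)=0$ implies
$\MM=0$.
\end{proposition}
\begin{proof}
Apply $\delta_U^!$ to the quasi-isomorphism of Lemma~\ref{le:kunneth}. By
\eqref{eq:diag}, the target becomes the complex $((\DD_U)^{n_\bullet},P_\bullet)$
shifted by $[-d]$, with operators acting by right multiplication by their
adjoints. This is $\MM^*[-d]$. The last assertion follows from
$\MM^{**}\simeq\MM$.
\end{proof}

\subsubsection*{Polyhedral sheaves}

\begin{definition}
An object $F\in\Db(\C_V)$ is \emph{polyhedral} if it is supported by a compact
set $K$ which has a homeomorphism with a finite simplicial complex such that
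the sheaves $H^j(F)$ are constant of finite rank on each open simplex. An object
of $\Db(\C_X)$ is \emph{locally polyhedral} if, near each point and in a chart,
it is isomorphic to a polyhedral one.
\end{definition}

No regularity is imposed on the embedding of $K$. We shall use three standard
facts.

First, an $\R$-constructible complex with compact support in $V$ is polyhedral,
by the triangulation theorem \cite[Prop.~8.2.5]{KS}. Cutting by closed balls,
we see that $\R$-constructible complexes are locally polyhedral.

Second, a polyhedral complex belongs to the triangulated subcategory generated
by the sheaves $\C_\tau$, where $\tau$ is a closed simplex of $K$. This follows
by truncation and by induction on the skeleta.

Third, a polyhedral complex $F$ is cohomologically constructible, and $D'F$ is
polyhedral. Indeed, cohomological constructibility and the Verdier dual
$D'F[2d]$ depend only on the space $K$ and the restriction of $F$ to it, so one
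may embed $K$ linearly in a Euclidean space. By
\cite[Prop.~3.4.3, 3.4.4 and 3.1.13]{KS}, we get $F\simeq D'D'F$ and
\begin{equation}\label{eq:TPsi}
T(D'F)\simeq\delta_V^!\rhom(q_1^{-1}F,q_2^{-1}\OO_V)
\simeq\rhom(F,\delta_V^!q_2^{-1}\OO_V)\simeq\Psi(F)[-2d].
\end{equation}
The canonical morphisms used here are defined in $\Db(\DD_V)$.

\begin{theorem}\label{th:perfect}
If $F\in\Db(\C_V)$ is polyhedral, then $\Psi(F)$ is strictly perfect on $V$.
\end{theorem}
\begin{proof}
Let $\mathcal P$ be the class of objects $G\in\Db(\C_V)$ such that $T(G)$ is
strictly perfect. It is a triangulated subcategory by Lemma~\ref{le:triang}, and
it contains $\C_V=\Sol(\OO_V)$ by Proposition~\ref{pr:dual}. By
\eqref{eq:TPsi} and the facts above, it is enough to prove that
$\C_K\in\mathcal P$ whenever $K\subset V$ is homeomorphic to a closed simplex.

\smallskip\noindent
(i) Consider the open set
\[
\Omega=\{(y,\xi,x)\in V\times\Sigma\times V;\ \re\langle x-y,\xi\rangle<0\}.
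\]
For $H\in\Db(\C_{V\times\Sigma})$, put
$\Phi(H)=Rp_!((H\boxtimes\C_V)_\Omega)$, where $p(y,\xi,x)=x$.

Let $\tau\subset V\times\Sigma$ be homeomorphic to a closed simplex. A
homeomorphism $Q\to\tau$ defines a function $\ell$ as in
Section~\ref{s:theta}, and Theorem~\ref{th:theta} gives
$\Phi(\C_\tau)\simeq\Sol(\Theta_\ell)$. By the same theorem and
Proposition~\ref{pr:dual}, $\Phi(\C_\tau)\in\mathcal P$. Since $K\times\Sigma$
has a finite triangulation, it follows that
$\Phi(\C_{K\times\Sigma})\in\mathcal P$.

\smallskip\noindent
(ii) Let $\pi(y,\xi,x)=(y,x)$. The fiber of $\Omega$ over $(y,x)$ is an open
hemisphere of $\Sigma$ if $x\neq y$, and is empty if $x=y$. Integration along
$\Sigma$ therefore induces an isomorphism
\[
R\pi_!\C_\Omega\simeq\C_{(V\times V)\setminus\Delta}[1-2d].
\]
Tensor the exact sequence
$0\to\C_{(V\times V)\setminus\Delta}\to\C_{V\times V}\to\C_\Delta\to0$ with
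$\C_{K\times V}$, and apply $Rq_{2!}$. Since $K$ is compact and contractible,
the projection formula yields a distinguished triangle
\[
\Phi(\C_{K\times\Sigma})[2d-1]\longrightarrow\C_V\longrightarrow\C_K
\xrightarrow{+1}.
\]
Its first two terms belong to $\mathcal P$, hence so does $\C_K$.
\end{proof}

\section{The Riemann--Hilbert correspondence}\label{s:RH}

We return to a general complex manifold $X$.

\begin{definition}\label{def:Rhol}
An object $\MM\in\Db(\DD_X)$ is \emph{$\R$-holonomic} if it is perfect and
$\Sol(\MM)$ belongs to $\Db_{\R\text{-c}}(\C_X)$. These objects form a full
subcategory $\Db_{\R\text{-hol}}(\DD_X)$.
\end{definition}

We compare this with the original definition in Section~\ref{s:char}.

Let $\mathcal I$ be an injective resolution of the $\DD_X$-module $\OO_X$. Its
terms are also injective over $\C_X$, so both $\Sol$ and $\Psi$ are computed as
$\shom^\bullet(\,\cdot\,,\mathcal I)$. Evaluation gives morphisms
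\[
\eta_F\colon F\to\Sol\Psi(F),\qquad\eps_\MM\colon\MM\to\Psi\Sol(\MM),
\]
which satisfy the adjunction identities
\begin{equation}\label{eq:adj}
\Psi(\eta_F)\circ\eps_{\Psi(F)}=\mathrm{id},\qquad
\Sol(\eps_\MM)\circ\eta_{\Sol(\MM)}=\mathrm{id}.
\end{equation}
We also have, functorially in $G\in\Db(\C_X)$,
\begin{equation}\label{eq:DR}
\rhom_{\DD_X}(\OO_X,\Psi(G))\simeq\rhom(G,\Sol(\OO_X))\simeq D'G.
\end{equation}

\begin{proposition}\label{pr:bidual}
\bnum
\item If $F$ is locally polyhedral, then $\Psi(F)$ is perfect and $\eta_F$ is an
isomorphism.
\item If $\MM$ is perfect and $\Sol(\MM)$ is locally polyhedral, then
$\eps_\MM$ is an isomorphism.
\enum
\end{proposition}
\begin{proof}
(i) The statement is local, so assume that $X=V$ and that $F$ is polyhedral. By
Theorem~\ref{th:perfect}, $\MM=\Psi(F)$ is strictly perfect. Write $\Sol(\MM)$
as in \eqref{eq:sol}.

\smallskip\noindent
(a) By \eqref{eq:adj} and \eqref{eq:DR}, $D'(\eta_F)$ has a right inverse. So
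$D'D'(\eta_F)$ has a left inverse. The biduality morphism is functorial and is
an isomorphism for $F$. Hence $\eta_F$ has a left inverse.

\smallskip\noindent
(b) Since $\OO_V\simeq\OO_V^*[d]$, we have
\[
\Sol(\MM^*)\simeq\rhom_{\DD_V}(\OO_V,\MM)[d]\simeq D'F[d].
\]
Apply $\RG_{\{x\}}$, and use
$\RG_{\{x\}}(V;D'F)\simeq\mathrm{Hom}(F_x,\C)[-2d]$. We find that the formal
transpose of \eqref{eq:sol}, acting on the Fr\'echet spaces $B_x^{n_j}$, has
cohomology $\mathrm{Hom}(H^j(F)_x,\C)$ in degree $-j$.

This cohomology is finite-dimensional, so the differentials have closed range.
The topological dual of this complex is $\Sol(\MM)_x$. By the Hahn--Banach
theorem,
\[
\dim H^j(\Sol(\MM))_x=\dim H^j(F)_x<\infty.
\]
By (a), $\eta_F$ is injective on these stalks. It is therefore an isomorphism.

\smallskip\noindent
(ii) By (i) and \eqref{eq:adj}, $\Sol(\eps_\MM)$ is an isomorphism. By (i) and
Lemma~\ref{le:triang}, the cone of $\eps_\MM$ is strictly perfect on small
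polydiscs. Its solution complex is zero, so it vanishes by
Proposition~\ref{pr:dual}.
\end{proof}

Since $\R$-constructible complexes are locally polyhedral, we have proved:

\begin{theorem}\label{th:RH}
Let $X$ be a complex manifold. For each $F\in\Db_{\R\text{\rm-c}}(\C_X)$, the
complex $\rhom(F,\OO_X)$ is perfect over $\DD_X$. The functor
\[
\Sol\colon\Db_{\R\text{\rm-hol}}(\DD_X)^{\mathrm{op}}\longrightarrow
\Db_{\R\text{\rm-c}}(\C_X)
\]
is an equivalence of categories, with quasi-inverse $F\mapsto\rhom(F,\OO_X)$.
\end{theorem}

\section{Remark: Characteristic varieties}\label{s:char}

In \cite{SKK2}, $\R$-holonomicity is a microlocal condition on a perfect complex
$\MM$. Its characteristic set, the support of
$\mathcal E^\R_X\otimes_{\DD_X}^L\MM$ in $T^*X$, is required to lie in a
subanalytic real Lagrangian set. It is proved there that $\Sol(\MM)$ is then
$\R$-constructible.

Conversely, assume that $G=\Sol(\MM)$ is $\R$-constructible. In a chart $U$, we
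have $\mathcal E_U^\R\simeq\mu_\Delta(\OO_{U\times U})[d]$. Applying
$\mu_\Delta$ in Lemma~\ref{le:kunneth}, we get
\[
\rhom_{\DD_U}(\MM,\mathcal E_U^\R)\simeq\mu_\Delta(G\boxtimes\OO_U)[d].
\]
The right-hand side is supported by the microsupport of $G$
\cite[Prop.~5.4.1 and Cor.~5.4.10]{KS}, which is subanalytic and Lagrangian. A
bounded complex of free modules of finite rank is exact at a point if and only
if its dual is. Hence the characteristic set of $\MM$ lies in this microsupport,
and Definition~\ref{def:Rhol} agrees with the microlocal one.

When $F$ is $\C$-constructible, $\Psi(F)$ is the extension to $\DD_X$ of the
regular holonomic complex attached to $F$ (see \cite{KK,Me}). So
Theorem~\ref{th:RH} extends the classical correspondence.

\section{Applications}

On $V$ our results are global. Let $\mathsf R=\Gamma(V;\DD_V)$ be the ring of
operators with entire coefficients. Theorem~\ref{th:perfect} and
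Proposition~\ref{pr:bidual} give:

\begin{proposition}
Every polyhedral complex on $V$, and in particular every $\R$-constructible
complex with compact support, is isomorphic in $\Db(\C_V)$ to a bounded complex
$(\OO_V^{n_\bullet},P_\bullet)$ in which the $P_j$ are matrices over
$\mathsf R$.
\end{proposition}

\begin{example}
The constant sheaf on the von Koch curve in $\C$ is the solution complex of
finitely many matrices of operators. So is the constant sheaf on an Alexander
horned sphere in $\R^3\subset\C^2$. Thus the solution complex of a perfect
complex may have finite-dimensional stalks without being $\R$-constructible.
\end{example}

Perfectness is also a finiteness property of classical spaces of functions.

\begin{proposition}
\bnum
\item Let $U\subset V$ be a bounded subanalytic pseudoconvex open set, or a
Jordan domain in $\C$. Then $\OO(U)$ is a finitely presented
$\mathsf R$-module. In particular, there are $f_1,\dots,f_k\in\OO(U)$ such that
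every holomorphic function on $U$ is of the form $\sum P_if_i$ with
$P_i\in\mathsf R$.
\item Let $M$ be a real analytic manifold with complexification $X$. The sheaf
of hyperfunctions on $M$ is locally finitely presented over $\DD_X$.
\enum
\end{proposition}
\begin{proof}
Consider a bounded complex of free modules of finite rank with cohomology in a
single degree $j$. It splits in degrees greater than $j$, so its module of
$j$-cocycles is a direct summand of a free module of finite rank. Its cohomology
is therefore finitely presented. For sheaves, the same holds locally.

\smallskip\noindent
(i) The sheaf $\C_U$ is polyhedral, by triangulation or by the Schoenflies
theorem. By Theorem~\ref{th:perfect} and Lemma~\ref{le:triang},
$\RG(V;\Psi(\C_U))$ is represented by a bounded complex of free
$\mathsf R$-modules of finite rank. It is isomorphic to
$\RG(U;\OO_V)\simeq\OO(U)$.

\smallskip\noindent
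(ii) Locally, the sheaf of hyperfunctions is $\Psi(\C_M)[d]$.
\end{proof}

In general, the cohomology sheaves of $\Psi(F)$ are not finitely generated, so
Theorem~\ref{th:RH} has to be stated for complexes. This is already visible for
a half-space, the geometry of Sato's example.

\begin{example}
Let $Z=\{\re x_1\geq0\}\subset V$. The complex $\Psi(\C_Z)=\RG_Z(\OO_V)$ is
perfect. The stalks of its cohomology sheaf $\Gamma_Z(\OO_V)$ are nonzero in the
interior of $Z$ and zero on its boundary, so this sheaf is not locally finitely
generated. But it is locally a quotient of the kernel of a morphism between free
modules of finite rank. Consequently, the sheaf of rings $\DD_X$ is not coherent
in any dimension $d\geq1$.
\end{example}

\begin{thebibliography}{SKK83}

\bibitem[BT]{BT} C.~A.~Berenstein and B.~A.~Taylor,
\emph{A new look at interpolation theory for entire functions of one variable},
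Adv. Math. \textbf{33} (1979), 109--143.

\bibitem[Br]{Br} J.-L.~Brylinski,
\emph{Transformations canoniques, dualit\'e projective, th\'eorie de Lefschetz,
transformations de Fourier et sommes trigonom\'etriques},
Ast\'erisque \textbf{140--141} (1986), 3--134.

\bibitem[DS]{DS} G.~Dito and P.~Schapira,
\emph{An algebra of deformation quantization for star-exponentials on complex
symplectic manifolds}, Comm. Math. Phys. \textbf{273} (2007), 395--414.

\bibitem[Kap]{Kap} M.~Kapranov,
\emph{Supersymmetry, differential operators of infinite order and theta
functions}, preprint (2024).

\bibitem[K75]{K1} M.~Kashiwara,
\emph{On the maximally overdetermined system of linear differential
equations,~I}, Publ. RIMS \textbf{10} (1975), 563--579.

\bibitem[K84]{K2} M.~Kashiwara,
\emph{The Riemann--Hilbert problem for holonomic systems},
Publ. RIMS \textbf{20} (1984), 319--365.

\bibitem[KK]{KK} M.~Kashiwara and T.~Kawai,
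\emph{On holonomic systems of microdifferential equations,~III},
Publ. RIMS \textbf{17} (1981), 813--979.

\bibitem[KS]{KS} M.~Kashiwara and P.~Schapira,
\emph{Sheaves on Manifolds}, Grundlehren Math. Wiss. \textbf{292},
Springer, 1990.

\bibitem[Kaw]{Kaw} T.~Kawai,
\emph{The Fabry--Ehrenpreis gap theorem and linear differential equations of
infinite order}, Amer. J. Math. \textbf{109} (1987), 57--64.

\bibitem[Ma]{Ma} A.~Martineau,
\emph{Les hyperfonctions de M.~Sato}, S\'eminaire Bourbaki, exp.~214 (1960/61).

\bibitem[Me]{Me} Z.~Mebkhout,
\emph{Une \'equivalence de cat\'egories} and
\emph{Une autre \'equivalence de cat\'egories},
Compositio Math. \textbf{51} (1984), 51--62 and 63--88.

\bibitem[PS]{PS} F.~Prosmans and J.-P.~Schneiders,
\emph{A topological reconstruction theorem for $\mathcal D^\infty$-modules},
Duke Math. J. \textbf{102} (2000), 39--86.

\bibitem[Sa]{Sa} M.~Sato,
\emph{Pseudo-differential equations and theta functions},
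Ast\'erisque \textbf{2--3} (1973), 286--291.

\bibitem[SKK73]{SKK1} M.~Sato, T.~Kawai and M.~Kashiwara,
\emph{Microfunctions and pseudo-differential equations},
Lecture Notes in Math. \textbf{287}, Springer, 1973, 265--529.

\bibitem[SKK83]{SKK2} M.~Sato, M.~Kashiwara and T.~Kawai,
\emph{Linear differential equations of infinite order and theta functions},
Adv. Math. \textbf{47} (1983), 300--325.

\bibitem[Sc]{Sc} P.~Scholze,
\emph{Geometrization of the real local Langlands correspondence},
lecture notes (2024).

\bibitem[Wh]{Wh} H.~Whitney,
\emph{Geometric Integration Theory}, Princeton University Press, 1957.

\end{thebibliography}

\end{document}
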